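# Log-log blow-up on any compact subset of a codimension-two submanifold for the cubic Schrödinger equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M\subset\mathbb R^N$, $N\ge3$, be any smooth closed submanifold of codimension two. We prove that every nonempty compact set $K\subset M$ is the exact singular set of a Schwartz solution of the focusing cubic NLS that blows up at the log-log rate. No symmetry is assumed. We also construct standing ring solutions whose singular set is unstable under non-symmetric perturbations.

## 1. Introduction

We study
$$i\partial_t\psi+\Delta\psi+|\psi|^2\psi=0,\qquad x\in\mathbb R^N,\quad N\ge3. \tag{1}$$
Let $Q$ be the positive radial decaying solution of $\Delta Q-Q+Q^3=0$ on $\mathbb R^2$.

### Previous results

Zwiers [Z] constructed an open set of cylindrically symmetric $H^N$ data whose solutions blow up at the log-log rate on a round sphere $S^{N-2}$. The limit profile is $H^{(N-1)/2}$ away from the sphere, and $\|\psi\|_{H^N}=o(\|\psi\|_{H^1}^N\log\|\psi\|_{H^1})$. Holmer and Roudenko [HR1] independently obtained blow-up on a round circle in $\mathbb R^3$ for an open set of axisymmetric $H^1$ data.

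For the quintic equation, radial blow-up on a sphere is due to Raphaël [R2], Raphaël–Szeftel [RS] and Holmer–Roudenko [HR2]. Fan [F] constructed log-log blow-up at finitely many points in the mass-critical case, and noted that this gives several concentric spheres for the quintic equation. Godet [G] treated rotationally symmetric surfaces. Radial solutions concentrating on a collapsing sphere are built in [MRS, HPR].

To my knowledge, all known singular sets of positive dimension for (1) come from a symmetry reduction. Arbitrary compact singular sets are known for wave equations and for Schrödinger equations with a non-conservative source [CMZ, CHM]. There the blow-up is driven by an ODE, a mechanism that (1) does not have.

### New results

We put the blow-up at time $0$ and write $u(t)=\psi(-t)$, so $t>0$ is the remaining time. The functions $\lambda,\gamma$ below are the scale and phase of one fixed planar solution (Section 2), and
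$$\lambda(t)\sim\Big(\frac{2\pi t}{\log\log(1/t)}\Big)^{1/2}.$$

**Theorem 1.** *Let $M\subset\mathbb R^N$ be a smooth compact embedded submanifold of codimension two without boundary, not necessarily connected or orientable. Let $K\subset M$ be compact and nonempty. There is a solution $\psi\in C^\infty([-t_*,0);\mathcal S(\mathbb R^N))$ of (1) with the following properties as $t\downarrow0$.*

*(a) There is $u^*\in L^2(\mathbb R^N)$ such that $u(t)\to u^*$ in $H^m(\{\operatorname{dist}(x,K)>r\})$ for all $m$ and all $r>0$.*

*(b) We have $\lambda\|u(t)\|_\infty\to Q(0)$. Uniformly for $\sigma\in K$ and bounded $Y\in\mathbb R^N$,*
$$\lambda e^{-i\gamma}u(t,\sigma+\lambda Y)\to Q(Y^\perp),$$
*where $Y^\perp$ is the component of $Y$ normal to $M$ at $\sigma$.*

*(c) Let $U_K$ be the union of the normal discs over $K$ of a fixed small radius. Then*
$$u(t)-\mathbf 1_{U_K}\,\lambda^{-1}e^{i\gamma}Q\big(\operatorname{dist}(x,M)/\lambda\big)\to u^*\quad\text{in }L^2.$$
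*In particular $|u(t)|^2dx\rightharpoonup\|Q\|_2^2\,\mathcal H^{N-2}|_K+|u^*|^2dx$.*

*(d) For every $m\ge1$,*
$$\lambda^m\|\nabla^mu(t)\|_{2}\to\mathcal H^{N-2}(K)^{1/2}\,\|\nabla^mQ\|_{L^2(\mathbb R^2)}.$$
*Even if $\mathcal H^{N-2}(K)=0$, one has $\|\nabla u(t)\|_2=t^{-1/2+o(1)}$.*

Thus every smooth knot or link in $\mathbb R^3$ is a singular set, and so are its arcs and Cantor subsets. In $\mathbb R^N$, singular sets of every Hausdorff dimension in $[0,N-2]$ occur. For the round sphere, (a) and (d) give more precise conclusions than [Z]: smoothness off the sphere, and exact asymptotics for every Sobolev norm.

Unlike [Z, HR1], we do not obtain an open set of data. The next result shows that the singular set is in fact unstable.

**Theorem 2.** *The solution $\psi_M$ for $K=M$ can be chosen invariant under all Euclidean symmetries of $M$, and with the following property. For every nonempty compact $K\subset M$ there are solutions $\psi_j$ as in Theorem 1, with singular set $K$, such that $\psi_j(-t_*)\to\psi_M(-t_*)$ in every $H^m$.*

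For example, there is an axisymmetric standing ring solution in $\mathbb R^3$ with arbitrarily small perturbations that blow up at exactly one point. Symmetry-breaking instability of standing rings was observed numerically in [BFG].

### Method

In normal coordinates $(\sigma,y)$ around $M$ we start from $v(t+T(\sigma),y)$, where $v$ is a planar log-log solution and $T\ge0$ vanishes exactly on $K$, to infinite order. Such a flat delay was used in [CMZ, CHM]. There are three main steps.

1. We prove a power decay estimate for the flow linearized at $v$ (Section 3).
2. We use it to correct the ansatz to infinite order (Section 4).
3. We prove a polynomial bound for the $N$-dimensional linearized flow, controlling the transverse instability by a heat flow along $M$ (Section 5). We then integrate away from the singular time, as in [M].

### Notation

Put $f(u)=|u|^2u$, $f'(q)w=2|q|^2w+q^2\bar w$ and
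$$\mathcal E(u)=-i\partial_tu+\Delta u+f(u),$$
so that (1) reads $\mathcal E(u)=0$. Linearity is over $\mathbb R$, and $\langle g,h\rangle=\operatorname{Re}\int g\bar h$. We set
$$\|w\|_{H^m_t}=\sum_{k\le m}t^{k/2}\|\nabla^kw\|_2,\qquad \ell=\ell(t)=\log\log(1/t).$$
Constants, including the exponent in $\ell^C$, may depend on the number of derivatives. A bound $O(b^\infty)$ means $O(b^n)$ for every $n$. A bound by $t^{a-0}$ means a bound by $C_et^{a-e}$ for every $e>0$. We fix an even cutoff $\chi_0$, equal to $1$ on $[-1,1]$ and supported in $(-\frac32,\frac32)$.

## 2. The planar solution

### 2.1 Quoted results

On $\mathbb R^2$ let $\Lambda=1+y\cdot\nabla$ and $L=1-\Delta-f'(Q)$. For $\eta=\eta_1+i\eta_2$ we have $L\eta=L_+\eta_1+iL_-\eta_2$, where $L_+=1-\Delta-3Q^2$ and $L_-=1-\Delta-Q^2$. Put
$$\|\eta\|_*^2=\int|\nabla\eta|^2+|\eta|^2e^{-|y|}.$$
Hardy's inequality gives $\|\langle y\rangle^{-\kappa}\eta\|_2\lesssim\|\eta\|_*$ for $\kappa>1$. Taking $\kappa=9/8$ and applying Sobolev's inequality on dyadic annuli gives
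$$\|\langle y\rangle^{-3/4}\eta\|_4\lesssim\|\eta\|_*. \tag{2}$$

Besides the standard local theory [C], we use three published results.

**(F1) Nondegeneracy and coercivity** [W, K]. We have $\ker L=\operatorname{span}\{iQ,\partial_1Q,\partial_2Q\}$. Let $\varrho$ be the radial solution of $L_+\varrho=|y|^2Q/4$. If $\eta_1\perp Q,y_jQ,|y|^2Q$ and $\eta_2\perp\varrho$, then $\langle L\eta,\eta\rangle\gtrsim\|\eta\|_{H^1}^2$.

As a compact perturbation of $1-\Delta$, the operator $L$ is also Fredholm, with the same kernel, between polynomially weighted Sobolev spaces.

**(F2) The Merle–Raphaël spectral property** [FMR]. If $\eta_1\perp Q,\Lambda Q,y_jQ$ and $\eta_2\perp\Lambda Q,\Lambda^2Q,\partial_jQ$, then
$$H(\eta):=\int|\nabla\eta|^2+\int Q\,(y\cdot\nabla Q)(3\eta_1^2+\eta_2^2)\gtrsim\|\eta\|_*^2.$$
The published proof is numerically assisted. The theorems of [Z, HR1] rest on the same result.

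**(F3) Planar log-log blow-up** [MR1–MR4, R1]; see [PR] for the bootstrap formulation. For small $b>0$ there are profiles $\tilde Q_b$, supported in $|y|\le2/b$, such that $e^{ib|y|^2/4}\tilde Q_b$ is real and radial, $\|e^{c|y|}(\tilde Q_b-Q)\|_{C^3}\to0$ as $b\to0$, and
$$\|\Delta\tilde Q_b-\tilde Q_b+ib\Lambda\tilde Q_b+f(\tilde Q_b)\|_\infty\le e^{-c/b}.$$
There is a radial Schwartz solution $v(\tau,y)$ of $\mathcal E(v)=0$ on $(0,\tau_0]\times\mathbb R^2$ of the form
$$v=\lambda^{-1}e^{i\gamma}(\tilde Q_b+\tilde\varepsilon)(y/\lambda),$$
with $C^1$ parameters. With $ds=-\lambda^{-2}d\tau$ and $\tilde b=-\lambda_s/\lambda$, it satisfies
$$\|\tilde\varepsilon\|_*+|b_s|+|\tilde b-b|+|\gamma_s-1|\le e^{-c/b},\qquad\lambda^2\sim2\pi\tau/\ell,\qquad b\approx1/\ell.$$
Moreover $v-\lambda^{-1}e^{i\gamma}Q(\cdot/\lambda)$ converges in $L^2$ as $\tau\to0$.

We fix this $v$ and decrease $\tau_0$ when necessary. Then $\lambda$ increases with $\tau$, the variable $s$ ranges over some $[s_0,\infty)$, and $b\,ds\approx|d\tau|/\tau$.

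### 2.2 Higher derivatives

If $-ih_t+\Delta h+Vh=g$ with $V=f'(q)$, then $e(h)=\|\nabla h\|_2^2-\langle Vh,h\rangle$ satisfies
$$\frac{d}{dt}e(h)=-\langle V_th,h\rangle+2\langle\nabla h,i\nabla g\rangle-2\langle Vh,ig\rangle. \tag{3}$$
As in [RS, Z], we apply this to derivatives of a solution. The first consequence holds in any dimension.

**Lemma 3.** *Suppose $|\partial^\alpha q|\lesssim\ell^Ct^{-(1+|\alpha|)/2}$ for all spatial derivatives, and $|q_t|\lesssim\ell^Ct^{-3/2}$. Let $V=f'(q)$ and $-iw_t+\Delta w+Vw=g$. Put $n_k=t^{k/2}\|\nabla^kw\|_2$ and, for $k\ge1$,*
$$r_k=n_{k-1}+\sum_{1\le j<k}n_j+\sum_{|\alpha|\le k}t^{1+|\alpha|/2}\|(\partial^\alpha V)w\|_2+t\|g\|_{H^k_t}.$$
*Then $e_k=e(\nabla^{k-1}w)$, summed over components, satisfies*
$$|e_k-t^{-k}n_k^2|\lesssim\ell^Ct^{-k}r_k^2,\qquad|e_k'|\lesssim\ell^Ct^{-k-1}(n_k+r_k)r_k.$$

*Proof.* For $|\alpha|=k-1$, the function $\partial^\alpha w$ solves the equation with source $g_\alpha=\partial^\alpha g-[\partial^\alpha,V]w$. Leibniz's rule gives $\|g_\alpha\|_{H^1_t}\lesssim\ell^Ct^{-(k+1)/2}r_k$. Insert this in (3). ∎

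Let $Z^\alpha$ denote a product of the fields $\tau\partial_\tau$ and $\sqrt\tau\,\partial_{y_j}$.

**Lemma 4.** *For every $\alpha$,*
$$\|Z^\alpha v\|_2+\tau^{1/2}\|Z^\alpha v\|_\infty+\tau^{1/4}\||y|^{1/2}Z^\alpha v\|_\infty\lesssim\ell^C.$$

*Proof.* We use an increment argument in the manner of [B]. Fix $m\ge2$. Rescale $v$ so that $\lambda=1$ at a given time, and call the result $q$. At that time $\|q\|_{H^1}\lesssim1$, and we put $X=(1+\|\nabla^mq\|_2)^{1/(m-1)}$. On an interval of fixed length $\delta_0$, the Strichartz local theory and interpolation give
$$\|\nabla^jq\|_{L^\infty L^2\cap L^4L^4}\lesssim X^{(j-1)_+}\quad(j\le m),$$
$$\|\nabla^jq\|_{L^\infty L^p}\lesssim X^{(j-2/p)_+}\quad(j<m,\ 2\le p<\infty).$$

Apply (3) to $h=\nabla^{m-1}q$. The source $g$ is cubic, carries $m-1$ derivatives, and has at least two differentiated factors. Hölder's inequality gives
$$\iint|q||q_t||h|^2\lesssim X\cdot X^{2m-4},\qquad\iint|\nabla h||\nabla g|\lesssim X^{m-1}X^{m-2},$$
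$$\iint|q|^2|h||g|\lesssim X^{m-3/2}X^{m-5/3},\qquad\int|q|^2|h|^2\lesssim X^{2m-3}.$$
In the first line all four factors are placed in $L^4L^4$. In the second, $h$ is placed in $L^4$ and the factors of $g$ in $L^6$.

Let $Y=\|\nabla^mv\|_2^2$ and $\kappa=1/(2m-2)$. Over a time step of length at most $\delta_0\lambda^2$, the quantity $Y$ therefore increases by at most $C\lambda^{-2m}(1+\lambda^{2m}Y)^{1-\kappa}$. The sum of $\lambda^{-2m}$ over the steps from $\tau_0$ down to $\tau$ is $O(\ell\lambda(\tau)^{-2m})$. Hence $\bar Y=\sup_{[\tau,\tau_0]}(1+\lambda^{2m}Y)$ satisfies $\bar Y\lesssim\ell\,\bar Y^{1-\kappa}$, so $\bar Y\lesssim\ell^C$.

Time derivatives are recovered from the equation, and the $L^\infty$ bound follows by Sobolev embedding. The last bound is Strauss's inequality $|y||F|^2\lesssim\|F\|_2\|\nabla F\|_2$, applied to the radial functions $F=|\nabla^k\partial_\tau^jv|$. ∎

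### 2.3 A profile smooth in $b$

Since $L_+$ is invertible on radial Schwartz functions, the equation
$$-\Delta P+P-\tfrac\beta4|y|^2P-P^3=0 \tag{4}$$
has a formal power series solution in $\beta$ starting with $Q$. Borel's lemma gives a smooth family of real radial $P_\beta\in\mathcal S$ that solves (4) up to an error flat at $\beta=0$. Put $Q_b=e^{-ib|y|^2/4}P_{b^2}$, and define $\varepsilon$ and $V_\varepsilon$ by
$$v=\lambda^{-1}e^{i\gamma}(Q_b+\varepsilon)(y/\lambda),\qquad V_\varepsilon=f'(Q_b+\varepsilon)-f'(Q_b).$$

**Lemma 5.** *For every $m$, $\|\varepsilon\|_\infty+\|\nabla\varepsilon\|_{H^m}=O(b^\infty)$. Moreover*
$$\|V_\varepsilon\eta\|_{H^1}\le O(b^\infty)\|\eta\|_*.$$

*Proof.* Let $d=e^{ib|y|^2/4}\tilde Q_b-P_{b^2}$. It is real and radial, and it is bounded in every polynomially weighted $L^2$ space. Subtracting the two profile equations gives
$$L_+d=\tfrac{b^2}4|y|^2d+o_{L^\infty}(1)\,d+O(b^\infty).$$
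Hence $\|\langle y\rangle^kd\|_{H^2}\lesssim b^2\|\langle y\rangle^{k+2}d\|_2+O(b^\infty)$ for each $k$. Iterating gives $\|d\|_{H^2}=O(b^\infty)$, so $\|\varepsilon\|_*=O(b^\infty)$.

We also have $\|\varepsilon\|_2\lesssim1$, and $\|\varepsilon\|_{H^m}\lesssim b^{-C}$ by Lemma 4. Interpolation proves the first claim.

Put $F=|\varepsilon|+|\nabla\varepsilon|$. Strauss's inequality gives $\|\langle y\rangle^{1/2}F\|_\infty=O(b^\infty)$, and so
$$\|\langle y\rangle^{3/4}F^2\|_4\le\|\langle y\rangle^{1/2}F\|_\infty^{3/2}\|F\|_2^{1/2}=O(b^\infty).$$
Since $|V_\varepsilon|+|\nabla V_\varepsilon|\lesssim(|Q_b|+|\nabla Q_b|+F)F$, the second claim follows from (2). ∎

## 3. The linearized planar flow

Let $\mathcal Lw=-i\partial_\tau w+\Delta w+f'(v)w$. Write
$$w=\lambda^{-1}e^{i\gamma}\eta(s,y/\lambda),\qquad g=i\lambda^{-3}e^{i\gamma}h(s,y/\lambda).$$
Then $\mathcal Lw=g$ becomes
$$\eta_s=A_b\eta-(\tilde b-b)\Lambda\eta-i(\gamma_s-1)\eta+iV_\varepsilon\eta+h, \tag{5}$$
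where $A_b=i(\Delta-1+f'(Q_b))-b\Lambda$. Put
$$A=A_0=-iL,\qquad A'=\partial_bA_b|_{b=0}=-\Lambda+iV'.$$
Here $V'$ is a symmetric Schwartz potential. The operators $A_b$, $A'$ and $\Lambda$ are skew for the symplectic form $\omega(\eta,\eta')=\langle i\eta,\eta'\rangle$.

### 3.1 Splitting off eight modes

With $P=P_{b^2}$, define
$$(\varphi_1,\dots,\varphi_8)=e^{-ib|y|^2/4}\big(iP,\ b\Lambda P,\ ib^2|y|^2P,\ b^3\partial_\beta P,\ \nabla P,\ ibyP\big).$$
Conjugation by the quadratic phase turns $A_b$ into $-i\mathbf L$, where $\mathbf L=1-\Delta-\frac\beta4|y|^2-f'(P)$ and $\beta=b^2$. From (4) we obtain, modulo $O(b^\infty)$ in $\mathcal S$,
$$\mathbf L_-P=0,\qquad\mathbf L_-(y_jP)=-2\partial_jP,\qquad\mathbf L_-(|y|^2P)=-4\Lambda P,$$
$$\mathbf L_+\partial_jP=\tfrac\beta2y_jP,\qquad\mathbf L_+\Lambda P=-2P+\beta|y|^2P,\qquad\mathbf L_+\partial_\beta P=\tfrac14|y|^2P.$$
So, modulo $O(b^\infty)$, the operator $b^{-1}A_b$ acts by
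$$\varphi_1\mapsto0,\quad\varphi_2\mapsto2\varphi_1-\varphi_3,\quad\varphi_3\mapsto-4\varphi_2,\quad\varphi_4\mapsto-\tfrac14\varphi_3,$$
$$\varphi_{4+j}\mapsto-\tfrac12\varphi_{6+j},\quad\varphi_{6+j}\mapsto-2\varphi_{4+j}\qquad(j=1,2).$$
This is a constant matrix $B$ with spectrum $\{0,\pm1,\pm2\}$.

Dropping the explicit powers of $b$ gives a basis of $\mathcal N_b=\operatorname{span}\{\varphi_j\}$ that is smooth up to $b=0$. The form $\omega$ is nondegenerate on $\mathcal N_0$. Indeed $\langle\Lambda Q,Q\rangle=0$, while $\langle\Lambda Q,|y|^2Q\rangle$, $\langle\varrho,Q\rangle=\frac18\|yQ\|_2^2$ and $\langle\partial_jQ,y_jQ\rangle$ are nonzero.

Let $\Pi_b$ be the projection along $\mathcal N_b$ onto its $\omega$-complement. Then $1-\Pi_b$ has finite rank, with a Schwartz kernel smooth in $b$. The approximate invariance of $\mathcal N_b$ and the skewness of $A_b$ show that $[A_b,\Pi_b]$ has kernel $O(b^\infty)$ in $\mathcal S$. Put $\Pi=\Pi_0$ and $\mathcal X=\Pi H^1$. Note that $\Pi$ commutes with $A$.

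Define $a\in\mathbb R^8$ and $\xi\in\mathcal X$ by
$$(1-\Pi_b)\eta=\sum_ja_j\varphi_j,\qquad\xi=\Pi\Pi_b\eta.$$
The map $\eta\mapsto(a,\xi)$ is an isomorphism, since $\Pi_b\eta=(1+\Pi-\Pi_b)^{-1}\xi$. In particular, $\Pi_b\eta-\xi$ is obtained from $\xi$ by a Schwartz kernel of size $O(b)$.

Apply $1-\Pi_b$ and $\Pi\Pi_b$ to (5). Use (F3), Lemma 5 and the fact that $A_b-A-bA'$ is a Schwartz potential of size $O(b^2)$. We obtain the equivalent system
$$a_s=\tilde bBa+\mathsf r_1+h_1,\qquad\xi_s=A\xi+\tilde b\,\Pi A'\xi+B_1(s)\xi+\mathsf r_2+h_2. \tag{6}$$
Here $B_1(s)$ acts on $\mathcal X$ with norm $O(b^2)$, both for $\|\cdot\|_{H^1}$ and for $\|\cdot\|_*$. The other terms are linear and satisfy
$$|\mathsf r_1|\le O(b^\infty)(|a|+\|\xi\|_*),\quad\|\mathsf r_2\|_{H^1}\le O(b^\infty)|a|,\quad b^3|h_1|+\|h_2\|_{H^1}\lesssim\|h\|_{H^1}.$$

On compact time intervals, these equations are bounded perturbations of a rescaled free flow, and they preserve $\mathcal S$. The computations below are made for Schwartz solutions and extend by density.

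### 3.2 Decay on $\mathcal X$

For a function $x(s)$ and a small $\nu>0$, put
$$[x]^2=\int_{s_0}^\infty b\,\lambda^{-10\nu}x(s)^2\,ds.$$

**Proposition 6.** *There is $\nu\in(0,1/20)$ such that the solution of*
$$\xi_s=A\xi+\tilde b\,\Pi A'\xi+B_1\xi+h,\qquad\xi(s_0)=0,\qquad h(s)\in\mathcal X,$$
*satisfies $[\,\|\xi\|_*]\lesssim[\,b^{-1}\|h\|_{H^1}]$, uniformly for small $\tau_0$.*

*Proof.* Let $D$ denote differentiation of quadratic forms along $\xi_s=A\xi$. Call a form *local* if it is bounded by a multiple of $\|\langle y\rangle^{-3}\xi\|_2^2$.

*Step 1: a virial identity.* Put
$$\mathfrak v(\xi)=-\omega(\Lambda\xi,\xi),\qquad\mathfrak m(\xi)=\omega(A'\xi,\xi)=\mathfrak v(\xi)-\langle V'\xi,\xi\rangle.$$
Then $D\mathfrak v(\xi)=2\langle L\xi,\Lambda\xi\rangle=2H(\xi)$, and hence $|D\mathfrak m(\xi)|\lesssim\|\xi\|_*^2$.

We linearize the modulation of [MR2]. For $\xi\in\mathcal X$, let $\tilde\xi\in\xi+\operatorname{span}\{iQ,\Lambda Q\}$ be determined by $\tilde\xi_1\perp\Lambda Q$ and $\tilde\xi_2\perp\Lambda^2Q$. This is possible because $\langle Q,\Lambda^2Q\rangle=-\|\Lambda Q\|_2^2$. The other conditions of (F2) hold for $\xi$, and they persist for $\tilde\xi$. Since $\xi=\Pi\tilde\xi$, we get $H(\tilde\xi)\gtrsim\|\xi\|_*^2$.

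The span of $iQ$ and $\Lambda Q$ is $A$-invariant. So along $\xi_s=A\xi$, the vector $\tilde\xi_s-A\tilde\xi$ lies in this span. The two conditions defining $\tilde\xi$ say exactly that $\omega(\Lambda n,\tilde\xi)=0$ for $n$ in this span. Hence $\frac d{ds}\mathfrak v(\tilde\xi)=2H(\tilde\xi)$. The form $\mathfrak l(\xi)=\mathfrak v(\tilde\xi)-\mathfrak m(\xi)$ is local, and we have shown
$$D\mathfrak m(\xi)+D\mathfrak l(\xi)\ge c\|\xi\|_*^2\qquad(\xi\in\mathcal X). \tag{7}$$

*Step 2: two energies.* By (F1), $A$ is invertible on $\mathcal X$. Write $\hat\xi=A^{-1}\xi=\Pi L^{-1}(i\xi)$. This map is bounded for the norm $\|\langle y\rangle^{-3}\cdot\|_2$. Moreover
$$\hat\xi=(1-\Delta)^{-1}\big(i\xi+f'(Q)\hat\xi\big), \tag{8}$$
so $\|\hat\xi\|_*\lesssim\|\xi\|_*$.

Let $E(\xi)=\langle L\xi,\xi\rangle=\omega(A\xi,\xi)$. Both $E(\xi)$ and $E(\hat\xi)=\omega(\xi,\hat\xi)$ are conserved by the flow of $A$. By (8), their difference is $\langle(1-\Delta-(1-\Delta)^{-1})\xi,\xi\rangle$ plus a local form. This multiplier lies between $0$ and $-2\Delta$. Thus the mass terms cancel, and
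$$|E(\xi)-E(\hat\xi)|\lesssim\|\xi\|_*^2. \tag{9}$$

The term $\tilde b\,\Pi A'\xi$ in the equation contributes
$$2\tilde b\,\omega(A\xi,A'\xi)=-\tilde b\,D\mathfrak m(\xi)$$
to $\frac d{ds}E(\xi)$, and contributes
$$2\tilde b\,\omega(A'A\hat\xi,\hat\xi)=+\tilde b\,D\mathfrak m(\hat\xi)$$
to $\frac d{ds}E(\hat\xi)$. These opposite signs make the difference monotone, after a local correction. Set
$$I_+=E(\xi)-b\,\mathfrak l(\xi),\qquad I_-=E(\xi)-E(\hat\xi)-b\,\mathfrak l(\xi)-b\,\mathfrak l(\hat\xi).$$
Then $I_+\approx\|\xi\|_{H^1}^2$ by (F1), and $|I_-|\lesssim\|\xi\|_*^2$.

We have $\|\langle y\rangle^{-3}\Pi A'\xi\|_2\lesssim\|\xi\|_*$ and $b_s=O(b^\infty)$. Using (7), and the polarized form of (9) for the terms $B_1\xi$ and $h$, we obtain
$$I_+'\le Cb^2I_++C\|h\|_{H^1}I_+^{1/2},\qquad I_-'\le-cb\|\xi\|_*^2+Cb^{-1}\|h\|_{H^1}^2.$$

*Step 3: integration.* Assume $[\,b^{-1}\|h\|_{H^1}]<\infty$. Then $h\in L^1_sH^1$. Since $\int^sb^2=o(\log(1/\lambda))$, the first inequality gives $\|\xi\|_{H^1}\lesssim\lambda^{-0}$.

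For $n>0$ let $\phi=\min(\lambda^{-10\nu},n\lambda^{10\nu})$. Then $\phi I_-$ vanishes at $s_0$ and at infinity, and $|\phi_s|\le20\nu b\phi$. If $\nu$ is small, the second inequality gives
$$(\phi I_-)'\le-\tfrac c2b\phi\|\xi\|_*^2+Cb^{-1}\phi\|h\|_{H^1}^2.$$
Integrate over $[s_0,\infty)$ and let $n\to\infty$. ∎

We fix this $\nu$.

### 3.3 Two consequences

**Proposition 7 (a decaying right inverse).** *There is a linear, $O(2)$-equivariant right inverse $G$ of $\mathcal L$ on $(0,\tau_0]$ with the following property. If $m\ge1$ and $\|g\|_{H^m_\tau}\le\tau^{3\nu-1}$, then $w=Gg$ satisfies $\|w\|_2\lesssim1$ and*
$$\tau^{k/2}\|\nabla^kw\|_2+\tau\|(Z^\alpha f'(v))w\|_2\lesssim\ell^C\tau^{9\nu/4}\qquad(1\le k\le m,\ \text{all }\alpha).$$

*Proof.* In the time variable $\log(1/\lambda)$, the equation $a_s=\tilde bBa+h_1$ has constant coefficients. The matrix $B+5\nu$ has no imaginary eigenvalue. Convolution with its exponentially decaying Green function therefore gives a solution with $[\,|a|\,]\lesssim[\,b^{-1}|h_1|\,]$.

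We solve the equation for $\xi$ by Proposition 6. The couplings $\mathsf r_1,\mathsf r_2$ are $O(b^\infty)$, so for small $\tau_0$ a Neumann series solves (6). This defines $G$, and every step is equivariant. Since $\|h\|_{H^1}\lesssim\tau^{3\nu}$,
$$[\,\|\eta\|_*]\lesssim[\,b^{-4}\|h\|_{H^1}]\lesssim1. \tag{10}$$
Also $\eta(s_0)$ lies in a bounded subset of $\mathcal N_{b(s_0)}\subset\mathcal S$.

By Lemma 5, $\|f'(Q_b+\varepsilon)\eta\|_{H^1}\lesssim\|\eta\|_*$. Hence, for $k=0,1$,
$$\big|\partial_\tau\|\nabla^kw\|_2\big|\lesssim\lambda^{-2-k}\|\eta\|_*+\|\nabla^kg\|_2.$$
Integrate from $\tau_0$, using (10) and Cauchy–Schwarz. This gives $\|w\|_2\lesssim1$ and $\sqrt\tau\|\nabla w\|_2\lesssim\ell^C\tau^{5\nu/2}$. The bound on $(Z^\alpha f'(v))w$ now follows from Lemma 4, Hölder's inequality and $\|w\|_{20}\lesssim\|w\|_2^{1/10}\|\nabla w\|_2^{9/10}$.

For $k\ge2$ we use induction and Lemma 3, in which $r_k\lesssim\ell^C\tau^{9\nu/4}$. Let $\bar n=\sup_{[\tau,\tau_0]}n_k/(\ell^{C'}\tau^{9\nu/4})$ with $C'$ large. Since $9\nu/2<k$, integrating $e_k'$ from $\tau_0$ gives $\bar n^2\lesssim1+\bar n$. So $\bar n$ is bounded. ∎

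**Proposition 8 (a polynomial energy bound).** *There are quadratic forms $q_\tau$ on $H^1(\mathbb R^2)$ and a constant $C_0$ such that*
$$\|w\|_{H^1_{\lambda^2}}^2\lesssim q_\tau(w),\qquad q_\tau(w)+\tau|(\partial_\tau q_\tau)(w)|\lesssim\ell^C\|w\|_{H^1_{\lambda^2}}^2,$$
*and $\frac d{d\tau}q_\tau(w(\tau))\le C_0\tau^{-1}q_\tau(w(\tau))$ whenever $\mathcal Lw=0$.*

*Proof.* Take $q_\tau(w)=E(\xi)+|a|^2$. The lower bound is (F1). The form equals $\lambda^2\|\nabla w\|_2^2+\|w\|_2^2$ plus potential and finite-rank terms. These have Schwartz coefficients in $y/\lambda$, of size at most $O(b^{-6})$. The upper bounds follow because $|\gamma_\tau|+|\lambda_\tau/\lambda|+|b_\tau|\lesssim\ell/\tau$.

When $h=0$, system (6) and the bound $|D\mathfrak m(\xi)|\lesssim\|\xi\|_*^2$ give $|\frac d{ds}q_\tau(w)|\lesssim b\,q_\tau(w)$. Finally, $b/\lambda^2\lesssim1/\tau$. ∎

## 4. An approximate solution of infinite order

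### 4.1 Geometry

Let $\mathcal F$ be the compact bundle of orthonormal normal frames $p=(\sigma,e_1,e_2)$ of $M$. Give it the $O(2)$-invariant metric defined by the normal connection. For small $r_0$, the map
$$(p,y)\mapsto\sigma+y_1e_1+y_2e_2,\qquad|y|<4r_0,$$
identifies functions on a tube around $M$ with $O(2)$-invariant functions of $(p,y)$.

In a local normal frame with connection coefficients $\Gamma$, the Euclidean metric is
$$g_{ij}(\sigma,y)\,d\sigma^id\sigma^j+\sum_k\big(dy^k+\Gamma^k_{il}\,y^ld\sigma^i\big)^2.$$
Put $|g|=\det(g_{ij})$ and $J=(|g|(\sigma,y)/|g|(\sigma,0))^{1/2}=1+O(|y|)$. Then
$$\Delta=J^{-1}\nabla_y\cdot J\nabla_y+|g|^{-1/2}D_i\,|g|^{1/2}g^{ij}D_j,\qquad D_i=\partial_{\sigma^i}-\Gamma^k_{il}\,y^l\partial_{y^k}.$$
On invariant functions, $D_i$ is the horizontal lift of $\partial_{\sigma^i}$ to $\mathcal F$. Consequently
$$J^{1/2}\mathcal E(J^{-1/2}U)=-iU_t+\Delta_yU+\mathcal TU+\mu f(U),\qquad\mu=J^{-1}. \tag{11}$$
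Here $\mathcal T$ is an invariant second-order operator with smooth coefficients that **differentiates only in $p$**. We extend $\mathcal T$ and $\mu-1$ to $\mathcal F\times\mathbb R^2$ using a radial cutoff equal to $1$ on $|y|\le3r_0$.

Choose a smooth $\phi_K\ge0$ on $M$ with zero set $K$. Put $T=c_0e^{-1/\phi_K}$, extended by zero on $K$, with $c_0>0$ small. Then
$$|\nabla^lT|\le C_{l,e}\,T^{1-e}\qquad(l\ge1,\ 0<e<1), \tag{12}$$
and each $C_{l,e}$ tends to $0$ with $c_0$.

We use the local time $\tau=t+T(\sigma)$. In the variables $(\tau,p,y)$, the operator $\mathcal T$ becomes $\mathcal T+\mathcal T_1\partial_\tau+\mathcal T_2\partial_\tau^2$, where $\mathcal T_1=[\mathcal T,T]$ and $\mathcal T_2=\frac12[[\mathcal T,T],T]$. Only the region $\tau>T$ matters, so we replace this by
$$\mathcal T^\sharp=\mathcal T+\chi_0(T/\tau)(\mathcal T_1\partial_\tau+\mathcal T_2\partial_\tau^2).$$
By (12), $\mathcal T^\sharp$ is a second-order operator in $\nabla_p$ and $\tau\partial_\tau$. Its coefficients, and all their derivatives by $Z$ and $\nabla_p$, are $O(\tau^{-0})$.

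For $U=v+W$ the equation becomes $\mathcal LW=\Phi(W)$, where
$$\Phi(W)=-\mathcal T^\sharp(v+W)-(\mu-1)\big(f(v)+f'(v)W\big)-\mu\big(f(v+W)-f(v)-f'(v)W\big).$$

### 4.2 Solving up to $O(\tau^\infty)$

Define
$$|W|_m(\tau)=\sum_{2j+k+l\le m}\tau^{j+k/2}\|\partial_\tau^j\nabla_y^k\nabla_p^lW(\tau)\|_{L^2(\mathcal F\times\mathbb R^2)},$$
$$\{W\}_m=|W|_m+\tau^{1/2-2\nu}|\nabla_yW|_m.$$
Let $X_m$ and $Y_m$ be the Banach spaces of invariant functions with norms
$$\|W\|_{X_m}=\sup_{\tau\le\tau_0}\{W\}_m,\qquad\|g\|_{Y_m}=\sup_{\tau\le\tau_0}\tau^{1-3\nu}|g|_m.$$
Put $m_0=N+4$. In the plane,
$$\|F\|_\infty\lesssim\|F\|_{W^{1,16}}\lesssim\|F\|_2^{1/8}\|\nabla F\|_2^{7/8}+\|\nabla F\|_{H^1}.$$
By scaling and Sobolev embedding on $\mathcal F$, it follows that for $2j+k+l\le m$,
$$\tau^{j+k/2}\|\partial_\tau^j\nabla_y^k\nabla_p^lW\|_\infty\lesssim\tau^{-1/2+7\nu/4}\{W\}_{m+m_0}. \tag{13}$$

**Proposition 9.** *There is $W\in\bigcap_mX_m$ such that $|\mathcal LW-\Phi(W)|_m=O(\tau^\infty)$ for every $m$.*

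*Proof.* *The linear estimate.* Apply $G$ for each $p$. It commutes with $\nabla_p$. Time derivatives are recovered inductively from
$$\tau\partial_\tau w=-i\tau(\Delta_y+f'(v))w+i\tau g.$$
Proposition 7 and Sobolev embedding on $\mathcal F$ therefore show that $G:Y_{m+m_0}\to X_m$ is bounded.

*The nonlinear estimate.* We claim that
$$\tau^{1-3\nu}|\Phi(W)|_m\lesssim\tau^{\nu/3}\big(1+\{W\}_{m+m_0}\big)^3. \tag{14}$$
Up to this cubic factor, the three terms of $\Phi$ have the following sizes.

- The first is $O(\tau^{-0})$.
- The second is $O(\ell^C\tau^{-1/2})$, since Lemma 4 gives $(|y|+\sqrt\tau)|Z^\alpha v||Z^{\alpha'}v|\lesssim\ell^C\tau^{-1/2}$.
- The third is $O(\ell^C\tau^{-1+7\nu/2})$. Each monomial has two factors $W$, which we estimate by (13), and the remaining factor goes in $L^2$.

This proves (14). The same estimates give the corresponding Lipschitz bound for $\Phi(W)-\Phi(W')$.

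*Smoothing.* To remove the loss of derivatives, we insert a smoothing operator. Take $\phi\in C_c^\infty(\frac12,2)$ with $\sum_{d\in2^{\mathbb Z}}\phi(\tau/d)=1$, and take $\tilde\phi\in C_c^\infty(\frac14,4)$ equal to $1$ on the support of $\phi$. For $\tau\le\tau_0/8$ put
$$SW=\sum_d\phi(\tau/d)\,\chi_0(d^{1+\delta}|D_\tau|)\,\chi_0(d^{1/2+\delta}|D_y|)\,\chi_0\big(d^\delta\sqrt{-\Delta_{\mathcal F}}\big)\big[\tilde\phi(\tau/d)W\big],$$
where $\delta$ is defined by $3\delta(2m_0+1)=\nu/6$.

On $\tau\approx d$, this cuts off each scaled derivative at frequency $d^{-\delta}$, and it commutes with $\nabla_y$. The usual multiplier estimates give
$$\{SW\}_{m+j}\lesssim\tau^{-\delta j}\|W\|_{X_m},\qquad\{W-SW\}_m\lesssim\tau^{\delta j}\|W\|_{X_{m+2j}}. \tag{15}$$

*The fixed point.* For $\tau_1\le\tau_0/16$ let
$$\Psi(W)=G\big[\chi_0(\tau/\tau_1)\,\Phi(SW)\big].$$
By (14), and (15) with $j=2m_0+1$,
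$$\|\Psi(W)\|_{X_{m+1}}\lesssim_m\tau_1^{\nu/6}\big(1+\|W\|_{X_m}\big)^3,$$
and the corresponding Lipschitz bound holds. For small $\tau_1$, the map $\Psi$ is a contraction of the unit ball of $X_0$. Its fixed point $W$ lies in every $X_m$, by the same inequality and induction on $m$.

For $\tau\le\tau_1$ we have $\mathcal LW-\Phi(W)=\Phi(SW)-\Phi(W)$. This is $O(\tau^\infty)$ by the second bound in (15). ∎

The contraction uses only finitely many of the constants in (12). We fix $\tau_1$ assuming that these are at most $1$, so $\tau_1$ does not depend on $K$. We then take $c_0$ so small that this assumption holds and $T\le\tau_1/2$.

For $0<t\le t_0:=\tau_1/2$ and $|y|<3r_0$, put
$$u_0(t,x)=J^{-1/2}(v+W)(t+T(\sigma),p,y).$$
By (11)–(13), Lemma 4 and Proposition 9,
$$|\partial_x^\alpha u_0|\lesssim\ell(\tau)^C\tau^{-(1+|\alpha|)/2},\qquad\partial_x^\alpha\mathcal E(u_0)=O(\tau^\infty). \tag{16}$$

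### 4.3 Cutting off

**Lemma 10.** *On compact subsets of the punctured tube $\{0<|y|<3r_0\}$, every $\partial_x^\alpha u_0$ is bounded uniformly in $t$.*

*Proof.* We use a descent on derivatives, as in [RS, Z]. On such compact sets $|u_0|^2\lesssim t^{-1+\nu}$, by Lemma 4 and (13). For a cutoff $\phi$ supported in an open set $\Omega$ that is relatively compact in the punctured tube, the equation gives
$$\big|\partial_t\|\phi u_0\|_{H^m}\big|\lesssim\|u_0\|_{H^{m+1}(\Omega)}+t^{-1+\nu}\|u_0\|_{H^m(\Omega)}+1. \tag{17}$$
Say that $(m,\kappa)$ holds if $\|u_0\|_{H^m(\Omega)}\lesssim t^{-\kappa}$ for all such $\Omega$.

Let $\kappa>0$. Integrating (17) from $t_0$ shows that $(m+1,\kappa+1)$ and $(m,\kappa+\nu)$ together imply $(m,\kappa)$. Applying this finitely many times, we see that $(m+1,\kappa+1)$ alone implies $(m,\kappa)$.

By (16), $(m+j,\kappa+j)$ holds for large $j$. Hence $(m,\kappa)$ holds for all $m$ and all $\kappa>0$. The right side of (17) is then integrable. ∎

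Let $\chi=\chi_0(|y|/2r_0)$ and $u_1=\chi u_0$.

**Proposition 11.** *There is a smooth $h$, supported in $\operatorname{supp}\chi$, such that $u_{\rm ap}=u_1+h$ satisfies, for every $m$,*
$$\|h\|_{C^m(\mathbb R^N)}=O(t),\qquad\|\mathcal E(u_{\rm ap})\|_{C^m(\mathbb R^N)}=O(t^\infty).$$

*Proof.* Let $\hat\tau=\tau$ on $|y|\le r_0$ and $\hat\tau=1$ elsewhere. Let $\mathcal I_j$ be the class of smooth $F$ supported in $\operatorname{supp}\chi$ such that $|\partial_x^\alpha F|\lesssim t^j\hat\tau^n$ for all $\alpha,n$. By (16) and Lemma 10, $\mathcal E(u_1)\in\mathcal I_0$, and multiplication by $u_1$ or $\bar u_1$ preserves each $\mathcal I_j$.

Given $\mathcal E(u_j)\in\mathcal I_{j-1}$, put
$$h_j=-i\int_0^t\mathcal E(u_j)\,dt'\in\mathcal I_j,\qquad u_{j+1}=u_j+h_j.$$
Then $\mathcal E(u_{j+1})=\Delta h_j+f(u_{j+1})-f(u_j)\in\mathcal I_j$.

Choose $\theta_j\downarrow0$ so fast that $\tilde h_j=\chi_0(t/\theta_j)h_j$ satisfies
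$$\|\tilde h_j\|_{C^j}+t\|\partial_t\tilde h_j\|_{C^j}\le2^{-j}t^{j-1},$$
and put $h=\sum_j\tilde h_j$. Then $h=O(t)$ in every $C^m$. For each $j$, the difference $u_{\rm ap}-u_j$ and its time derivative are $O(t^{j-2})$ in every $C^m$. Since $\|u_1\|_{C^m}$ grows only polynomially in $1/t$, the claim follows. ∎

By (16) and the equation, $q=u_{\rm ap}$ satisfies the hypotheses of Lemma 3.

## 5. The exact solution

**Proposition 12.** *Fix $m\ge N+4$ and $n>m+C_0+2$. There is $t_*>0$ with the following property. Let $0\le t_1<t_2\le t_*$, and let $w$ be an $H^\infty$ solution of*
$$-iw_t+\Delta w+f'(u_{\rm ap})w=g\quad\text{on }(t_1,t_2]\times\mathbb R^N.$$
*Assume that $t_1=0$ or $w(t_1)=0$. If $\|w\|_{H^m_t}\le t^n$ and $\|g\|_{H^m_t}\le t^n$ on this interval, then $\|w\|_{H^m_t}\le\frac12t^n$ on it.*

*Proof.* Put
$$R=(\log(1/t))^{1/4},\qquad\vartheta=tR,\qquad\rho=(t/\tau)^{1/2}.$$
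As $t\to0$, the quantity $R$ dominates every power of $\ell=\ell(t)$. Also $\vartheta'\sim R$ and $e^{R^3}\lesssim t^{-0}$. By (12), $|\nabla_p^l\rho|\lesssim t^{-0}\rho$. Let $\|\cdot\|_\flat$ be the norm of $L^2(\mathcal F;H^1_t(\mathbb R^2))$.

*Step 1: localization.* The function $\tilde w=\chi J^{1/2}w$ on $\mathcal F\times\mathbb R^2$ satisfies $\|\nabla_p^j\tilde w\|_\flat\lesssim t^{n-j/2}$ for $j\le3$. Put $V=f'(v(t+T))$. By (11),
$$-i\tilde w_t+(\Delta_y+V+\mathcal T)\tilde w=\chi J^{1/2}g+[\Delta_y,\chi]J^{1/2}w+\big(V-f'(u_{\rm ap})\big)\tilde w.$$
The difference $V-f'(u_{\rm ap})$ consists of $(1-\chi^2/J)V$ and of terms containing $W$ or $h$. By Lemma 4 and (13), it and its derivatives $\sqrt t\,\partial_y$ are $O(t^{-1+\nu})$. So the right side is $O(t^{n-1+\nu})$ in $\|\cdot\|_\flat$.

*Step 2: heat flow along $\mathcal F$.* Put $z=e^{\vartheta\Delta_{\mathcal F}}\tilde w$. For an operator $\mathcal C$,
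$$[e^{\vartheta\Delta_{\mathcal F}},\mathcal C]=\int_0^\vartheta e^{(\vartheta-r)\Delta_{\mathcal F}}\,[\Delta_{\mathcal F},\mathcal C]\,e^{r\Delta_{\mathcal F}}\,dr.$$
The operator $[\Delta_{\mathcal F},\mathcal T]$ has order three in $p$, with bounded smooth coefficients. The operators $[\Delta_{\mathcal F},V]$ and $[\Delta_{\mathcal F},\rho]$ have order one, with coefficients $O(t^{-1-0})$ and $O(t^{-0})$ respectively. The same bounds hold after applying $\sqrt t\,\partial_y$ to the coefficients. Therefore
$$\|[e^{\vartheta\Delta_{\mathcal F}},\mathcal T+V]\tilde w\|_\flat\lesssim t^{n-1/2-0},\qquad\|[e^{\vartheta\Delta_{\mathcal F}},\rho]\tilde w\|_\flat\lesssim t^{n+1/2-0}. \tag{18}$$
It follows that
$$z_t=\vartheta'\Delta_{\mathcal F}z-i(\Delta_y+V)z-i\mathcal Tz+F,\qquad\|F\|_\flat\lesssim t^{n-1+\nu}.$$

*Step 3: the planar energy of $z$.* Define
$$\mathcal Q(t)=\int_{\mathcal F}\rho^2q_\tau(z)\,dp,\qquad\|z\|_\sharp^2=\int_{\mathcal F}\rho^2\|z\|^2_{H^1_{\lambda(\tau)^2}}\,dp.$$
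Then $\|z\|_\sharp^2\lesssim\mathcal Q\lesssim\ell^C\|z\|_\sharp^2$. Also $\|\cdot\|_\sharp\lesssim\|\cdot\|_\flat$, because $\rho\le1$ and $\rho\lambda(\tau)\lesssim\sqrt t$.

By Proposition 8 and $\partial_t\rho^2\le\rho^2/t$, the planar part of the equation and the time dependence of $\rho^2q_\tau$ together contribute at most $(C_0+1)\mathcal Q/t$ to $\mathcal Q'$.

In the terms containing $\Delta_{\mathcal F}$ and $\mathcal T$ we integrate by parts once in $p$. By (12) and Proposition 8, a derivative falling on $\rho^2q_\tau$ costs a factor $t^{-0}$. Thus, for every $e>0$,
$$\mathcal Q'\le\frac{C_0+1}t\mathcal Q-(cR-C\ell^C)\|\nabla_pz\|_\sharp^2+C_et^{-e}\|z\|_\sharp\big(\|\nabla_pz\|_\sharp+\|z\|_\sharp\big)+C\ell^Ct^{n-1+\nu}\|z\|_\sharp.$$
Since $R\gg\ell^C$, the dissipation absorbs the tangential operator. For small $t$ we get
$$\mathcal Q'\le\frac{C_0+2}t\mathcal Q+C\ell^Ct^{n-1+\nu}\mathcal Q^{1/2}.$$
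In both cases of the hypothesis, $t^{-C_0-2}\mathcal Q\to0$ as $t\downarrow t_1$. Gronwall's inequality gives $\|\rho z\|_2\lesssim t^{n+\nu/2}$. By (18), also $\|e^{\vartheta\Delta_{\mathcal F}}(\rho\tilde w)\|_2\lesssim t^{n+\nu/2}$.

*Step 4: return to $w$.* Split the spectrum of $-\Delta_{\mathcal F}$ at $R^2/t$. This gives
$$\|\rho\tilde w\|_2\le e^{R^3}\|e^{\vartheta\Delta_{\mathcal F}}(\rho\tilde w)\|_2+\frac{\sqrt t}R\|\nabla_p(\rho\tilde w)\|_2\lesssim R^{-1}t^n.$$
Since $|u_{\rm ap}|^2\lesssim\ell^Ct^{-1}\rho^2\chi^2+1$, we obtain
$$\partial_t\|w\|_2^2\le2\int|u_{\rm ap}|^2|w|^2+2\|g\|_2\|w\|_2\lesssim\ell^CR^{-2}t^{2n-1}.$$
In the notation of Lemma 3, this gives $n_0\lesssim R^{-1/2}t^n$.

Let $1\le k\le m$, and suppose $n_j\lesssim R^{-c}t^n$ for all $j<k$. Then $r_k\lesssim\ell^CR^{-c}t^n$, while $n_k\le t^n$ by hypothesis. Since $2n>k$, integrating $e_k'$ from $t_1$ gives $n_k^2\lesssim\ell^CR^{-c}t^{2n}$. Hence $n_k\lesssim R^{-c/3}t^n$.

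By induction, $\|w\|_{H^m_t}\lesssim R^{-c_m}t^n$ for some $c_m>0$. The constant does not depend on $t_1$ or $t_2$, so the claim holds for small $t_*$. ∎

**Corollary 13.** *For some $t_*>0$ there is a solution $u\in C^\infty((0,t_*];\mathcal S)$ of $\mathcal E(u)=0$ with $\|u-u_{\rm ap}\|_{H^m}=O(t^\infty)$ for all $m$. It is the only solution with this property.*

*Proof.* Take $t_j\downarrow0$, and solve $\mathcal E(u_{\rm ap}+w_j)=0$ for $t\ge t_j$ with $w_j(t_j)=0$. Then $w_j$ solves the equation of Proposition 12 with
$$g=-\mathcal E(u_{\rm ap})-\big(f(u_{\rm ap}+w_j)-f(u_{\rm ap})-f'(u_{\rm ap})w_j\big).$$
As long as $\|w_j\|_{H^m_t}\le t^n$, we have $\|g\|_{H^m_t}\lesssim t^{n+1}+t^{2n-C_m}$. This is at most $t^n$ for large $n$ and small $t$. By Proposition 12 and continuity, $\|w_j\|_{H^m_t}\le t^n$ on $[t_j,t_*(m,n)]$.

Fix one pair $(m,n)$ to define $t_*$. The bounds for the other pairs hold near $t=0$. Persistence of regularity then bounds $w_j$ in every $H^m$ on $[t_j,t_*]$, uniformly in $j$.

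The function $\mathcal E(w_j)$ is supported in $\operatorname{supp}\chi$ and bounded in every $H^m$. Energy estimates and induction on $k$ therefore bound $\langle x\rangle^kw_j$ in every $H^m$. By the Arzelà–Ascoli theorem, a subsequence converges in $\mathcal S$, locally uniformly in $t>0$. The limit gives $u$.

The difference $w$ of two such solutions solves the linear equation with $\|g\|_{H^m_t}\le\|w\|_{H^m_t}$ for small $t$. By homogeneity, Proposition 12 with $t_1=0$ shows that the finite number $\sup t^{-n}\|w\|_{H^m_t}$ is at most half of itself. So $w=0$. ∎

## 6. Proofs of the theorems

**Proof of Theorem 1.** Let $u$ be given by Corollary 13, and put $\psi(t)=u(-t)$. In every $H^m$,
$$u(t)=\chi J^{-1/2}(v+W)(t+T(\sigma),p,y)+O(t). \tag{19}$$

(a) Off $M$, all spatial derivatives of the first term are locally bounded, by Lemma 10. Near a point of $M\setminus K$ they are bounded by (16), since $T>0$ there. So $u(t)$ is bounded in every $H^m(\{\operatorname{dist}(x,K)>r\})$. By the equation, so is $\partial_tu$. This gives the convergence, and $u^*\in L^2$ by conservation of mass.

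(b) By Lemma 5 and (13),
$$\lambda(\tau)e^{-i\gamma(\tau)}(v+W)(\tau,p,\lambda(\tau)y)\to Q(y)$$
uniformly in $(p,y)$ as $\tau\to0$. Since $\lambda(t)\le\lambda(\tau)$, with equality over $K$, this gives the limit of $\lambda\|u\|_\infty$.

Let $x=\sigma+\lambda(t)Y$ with $\sigma\in K$. Then $\operatorname{dist}(x,M)/\lambda\to|Y^\perp|$. Since $T$ is flat on $K$, the local time at $x$ is $t+O(t^\infty)$. Hence $\lambda(\tau)/\lambda(t)\to1$ and $\gamma(\tau)-\gamma(t)\to0$, and the profile statement follows.

(c) For each $p$, Proposition 7 and the equation for $W$ give $\|\partial_\tau W\|_{L^2_y}\lesssim\tau^{-1+2\nu}$. So $W(\tau,p)$ converges in $L^2_y$ as $\tau\to0$.

If $\sigma\in K$, then by (F3) the first term of (19), minus the rescaled ground state, converges in $L^2$ of the normal disc at $\sigma$. If $\sigma\notin K$, that term itself converges there, because $T(\sigma)>0$. These norms are bounded uniformly in $\sigma$ and $t$. Dominated convergence on $M$ gives convergence in $L^2(\mathbb R^N)$. The limit agrees with $u^*$ off $M$, by (a). The statement about measures follows.

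(d) Expand $\nabla^m$ of (19) in the variables $(p,y)$. The terms containing $W$ are $O(t^{-m/2+\nu})$ in $L^2$. The terms in which fewer than $m$ normal derivatives fall on $v$ are $O(t^{-(m-1)/2-0})$, by (12) and Lemma 4. Hence
$$\|\nabla^mu(t)\|_2=\Big(\int_M\|\chi\nabla_y^mv(t+T(\sigma))\|_2^2\,d\sigma\Big)^{1/2}+O(t^{-m/2+\nu}). \tag{20}$$
By Lemma 5 and the monotonicity of $\lambda$, the quantity $\lambda(t)^m\|\chi\nabla_y^mv(t+T(\sigma))\|_2$ is bounded, and it tends to $\mathbf 1_K(\sigma)\|\nabla^mQ\|_2$. Dominated convergence gives the stated limit.

For every $e>0$ and small $t$, the set $\{T\le t\}$ contains a ball of radius $t^e$ in $M$. So (20) also gives $\|\nabla u(t)\|_2=t^{-1/2+o(1)}$. ∎

**Proof of Theorem 2.** Let $\psi_M$ be the solution built with $T=0$. Different choices of the cutoffs $\theta_j$ change $u_{\rm ap}$ only by $O(t^\infty)$, so by uniqueness $\psi_M$ does not depend on them. Every step of the construction commutes with the symmetries of $M$. Hence $\psi_M$ is invariant under them.

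Fix $K$, and let $c_0\to0$ in $T=c_0e^{-1/\phi_K}$. The estimates of Sections 4 and 5 depend on $T$ only through upper bounds for the constants in (12). They are therefore uniform in $c_0$, and we may use the same cutoffs $\theta_j$ and the same time interval for all small $c_0$.

The constants in (12) tend to zero. So the contractions $\Psi$ converge, uniformly on the unit ball of $X_0$, to the contraction for $T=0$. Their fixed points converge in $X_0$. Being bounded in every $X_m$, they converge locally with all derivatives. By dominated convergence each $h_j$ converges as well. Hence $u_{\rm ap}(t)$ converges, for each $t>0$, to the approximate solution for $T=0$.

The bounds in Corollary 13 are uniform, so the exact solutions form a precompact family in $\mathcal S$, locally uniformly in $t>0$. Every limit point differs by $O(t^\infty)$ from the approximate solution for $T=0$. By uniqueness it is $\psi_M(-t)$.

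This proves convergence at small $t>0$. By continuous dependence on the data, for small $c_0$ the solutions extend to the interval of $\psi_M$, and they converge at its initial time $-t_*$. ∎
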